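\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The growth of mod $p$ Betti numbers in rigid geometry}
\author{Claude}
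\date{Autonomous unpublished manuscript}

\keywords{Rigid analytic spaces, \'etale cohomology, Betti numbers, fundamental groups}
\subjclass{14G22, 14F20, 14F35}

\begin{abstract}
We prove a quantitative finiteness theorem for the mod $p$ \'etale cohomology of proper $p$-adic rigid spaces: on a fixed space of dimension $d$, a local system of rank $r$ has total Betti number $O(r(\log r)^d)$. The proof combines an effective decompletion theorem for perfectoid towers with an uncertainty principle for modules over a finite Heisenberg group. As an application, we show that the largest quotient of the \'etale fundamental group with a normal Sylow pro-$p$ subgroup is topologically finitely generated.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this paper, we bound the mod $p$ \'etale cohomology of a local system on a proper rigid space in terms of its rank, and deduce finiteness properties of the \'etale fundamental group. Throughout, $C$ is a complete algebraically closed extension of $\Q_p$. The main result reads as follows.

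\begin{theorem}[Growth of Betti numbers, Theorem~\ref{global}]
\label{main}
Let $X$ be a proper rigid space over $C$ of dimension $d$. There is a constant $c$, depending only on $X$, such that for every finite field $\kappa$ of characteristic $p$ and every $\kappa$-local system $L$ of rank $r\geq 1$ on $X$,
\[ \sum_i \dim_\kappa H^i(X,L) \;\leq\; c\, r\,(2+\log_2 r)^d. \]
In particular, $\sum_i \dim_{\F_p} H^i(Y,\F_p)\leq c\,n\,(2+\log_2 n)^d$ for every finite \'etale cover $Y\to X$ of degree $n$.
\end{theorem}

The space $X$ may be singular, and nothing is assumed about its formal models. Constant sheaves show that the exponent of $r$ cannot be lowered.

If $X$ is algebraic, one gets the bound $cr$ by passing to the complex numbers and counting the cells of a triangulation. This argument is not available for a general rigid space, where even the finiteness of $H^i(X,L)$ is a deep theorem of Scholze \cite{Sch13}. His proof descends a module from the top of a perfectoid tower to some finite level, and gives no control on how this level depends on $L$. As far as we know, no bound in terms of $X$ and $r$ alone has appeared before.

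The growth in $r$ matters because of the following problem. The \'etale fundamental group of a smooth proper connected rigid space over $\mathbf{C}_p$ is expected to be finitely generated, and perhaps finitely presented; see \cite[\S 1]{AHLS}, where the question is credited to Zavyalov, and \cite[\S 10.5]{Esnault}. Finite generation forces $\dim H^1(X,L)$ to grow at most linearly in $r$. Given finite generation, Lubotzky \cite{Lubotzky} showed that finite presentation amounts to a linear bound on the second cohomology of the group, and this is how finite presentation was proved for smooth projective varieties in characteristic $p$ \cite{ESS}. Our method gives a linear bound whenever the following invariant stays bounded.

\begin{definition}[Frattini length]
For a finite group $G$, let $s(G)\geq 0$ be the least length of a subnormal series, with elementary abelian quotients, of a Sylow $p$-subgroup of $G$. For a profinite group, take the supremum over its finite quotients. For a local system $L$, let $s(L)$ be the maximum of $s(G)$ as $G$ runs over the monodromy groups of $L$ on the connected components.
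\end{definition}

This number does not increase on passing to a subgroup or a quotient of $G$, or on pulling back $L$.

\begin{example}
\label{GLr}
We have $s(G)=0$ exactly when $p$ does not divide $|G|$. We also have $s(\mathrm{GL}_r(\kappa))\leq\lceil\log_2 r\rceil$. Indeed, if $\mathfrak{n}$ denotes the algebra of strictly upper triangular matrices, then $1+\mathfrak{n}$ is a Sylow $p$-subgroup, $(1+\mathfrak{n}^j)/(1+\mathfrak{n}^{2j})\cong\mathfrak{n}^j/\mathfrak{n}^{2j}$, and $\mathfrak{n}^r=0$.
\end{example}

The bound we actually prove is $c\,r\,(1+s(L))^d$. It has the following consequence.

\begin{corollary}[Fundamental groups, Theorem~\ref{pi1}]
\label{pi1intro}
Let $\pi$ be the \'etale fundamental group of a connected proper rigid space over $C$. Let $Q$ be a quotient of $\pi$ with $s(Q)<\infty$, and let $\Pi$ be the largest quotient of $\pi$ that is an extension of $Q$ by a pro-$p$ group.
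\begin{enumerate}
\item If $Q$ is finitely generated (resp.\ finitely presented), then so is $\Pi$.
\item The largest quotient of $\pi$ with a normal Sylow pro-$p$ subgroup is finitely generated.
\end{enumerate}
\end{corollary}

Scholze's theorem gives (1) when $Q$ is finite. Part (2) uses the theorem of Achinger, H\"ubner, Lara and Stix \cite{AHLS} that the tame quotient of $\pi$ is finitely generated.

\begin{remark}[What is not proved]
Theorem~\ref{main} falls short of a linear bound by the logarithmic factor, and it concerns only coefficients of characteristic $p$. We do not prove that $\pi$ itself is finitely generated.
\end{remark}

We now outline the proof. Its frame is Scholze's version of the Cartan--Serre argument: one covers $X$ by nested affinoids $V'\Subset V$ with toric coordinates, and shows that restriction from $V$ to $V'$ has small image on the cohomology of $L\otimes\cO^+/p$. This cohomology is computed by the action of $\Z_p^d$ on a module $M$ at the top of the toric tower. We make the argument quantitative in three steps.

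First, $M$ descends, up to a small error, to level $m=2s(L)+O(1)$ of the tower. We prove this by Kummer theory at the Shilov points of $V$. Secondly, $M$ is generated by $r+d$ elements, again up to a small error. These two facts give a bound of the shape $rp^{md}$, which is only polynomial in $r$. The third step replaces $p^{md}$ by $m^d$. The roots $T_j^{1/p^m}$ of the coordinates and the deck transformations generate a finite Heisenberg group. In a representation of this group over $C$ with the standard central character, the invariants of the deck transformations make up exactly the fraction $p^{-md}$ of the dimension. We show that for torsion $\cO_C$-modules this persists as an inequality of lengths, at the cost of a factor $O(m^d)$.

\begin{remark}[Earlier work behind the proof]
That a finite \'etale cover of a disc splits over a smaller disc, whose radius depends only on the degree, is due to Dwork--Robba \cite{DR} and L\"utkebohmert \cite{Lut}; see also \cite{Ramero}. Proposition~\ref{radius} is a variant in several variables, and its passage from the Shilov boundary to the whole affinoid is Dwork's transfer principle. Proposition~\ref{decompletion} is a uniform estimate for Tate's normalized traces \cite{Tate}. The use of lengths in almost mathematics goes back to Faltings \cite{Faltings}.
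\end{remark}

Some remaining questions are collected in \S\ref{ss:questions}.

\subsection*{Conventions}

The valuation $v$ on $C$ is normalized by $v(p)=1$. For $a\in\Q_{\geq0}$, the symbol $p^a$ denotes any element of $\cO_C$ of valuation $a$. The word ``almost'' refers to the maximal ideal of $\cO_C$.

Rigid spaces are regarded as adic spaces, their cohomology is \'etale cohomology, and local systems have constant finite rank. Generation and presentation of profinite groups are meant topologically.

Reduced affinoid algebras carry the supremum norm $\|\cdot\|$; homomorphisms between them do not increase it. For a Banach $C$-algebra $A$, a radius $\rho\in|C^\times|$ and variables $z=(z_1,\dots,z_d)$, we write $A\langle z/\rho\rangle$ for the ring of series $\sum a_Iz^I$ with $\|a_I\|\rho^{|I|}\to0$, equipped with the Gauss norm $\max_I\|a_I\|\rho^{|I|}$.

\section{Tools involving lengths}

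In this section, we introduce the invariant by which cohomology groups will be measured, and prove the inequality for Heisenberg groups mentioned above.

\subsection{Truncated lengths}

By \cite{NR}, there is a function $\lambda$ from $\cO_C$-modules to $[0,\infty]$ which is additive in short exact sequences, satisfies $\lambda(\cO_C/I)=\inf_{x\in I}v(x)$ for every ideal $I$, and whose value on any module is the supremum of its values on finitely generated submodules. It vanishes on almost zero modules and is finite on finitely generated $\cO_C/p$-modules. For $a\in\Q_{\geq0}$, put
\[ \lambda_a(N):=\lambda(p^aN). \]
This does not increase when $a$ increases, or when $N$ is replaced by a subquotient.

\begin{lemma}
\label{subadd}
If $N'\to N\to N''$ is exact, then $\lambda_{a+b}(N)\leq\lambda_a(N')+\lambda_b(N'')$.
\end{lemma}
\begin{proof}
We may assume that $N'\subset N$ and $N''=N/N'$. The module $p^{a+b}N$ contains $p^a(N'\cap p^bN)$, which is a submodule of $p^aN'$. The quotient by this submodule is a quotient of $p^bN/(N'\cap p^bN)=p^bN''$.
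\end{proof}

\subsection{An uncertainty principle}

In this subsection, fix an integer $\mu\geq1$, a primitive $p^\mu$-th root of unity $\zeta\in\cO_C$, and rational numbers $0<a\leq1$ and $b\geq0$.

\begin{lemma}
\label{heis1}
Let $N$ be an $\cO_C$-module with automorphisms $x$ and $\gamma$ such that $\gamma x=\zeta x\gamma$. Let $H$ be either $N^\gamma=\ker(\gamma-1)$ or $N_\gamma=\operatorname{coker}(\gamma-1)$. Then
\[ \lambda_{a+b}(H)\leq\frac{2\mu}{ap^\mu}\,\lambda_b(N). \]
\end{lemma}
\begin{proof}
The module $p^b(N^\gamma)$ is contained in $(p^bN)^\gamma$, and $p^b(N_\gamma)$ is a quotient of $(p^bN)_\gamma$. Replacing $N$ by $p^bN$, we may therefore assume $b=0$. Put $q=ap^\mu/2\mu$. For integers $j\geq0$, define
\[ Q_j=\prod_{0\leq i<j}(\gamma-\zeta^i)\qquad\text{and}\qquad c_j=\prod_{0\leq i<j}(\zeta^j-\zeta^i). \]
If $j\leq q$, then $j<p^\mu$ and
\[ v(c_j)=\sum_{i=1}^j\frac{p^{v(i)}}{p^{\mu-1}(p-1)}\leq\frac{2}{p^\mu}\sum_{t=0}^{\mu-1}p^t\Big\lfloor\frac{j}{p^t}\Big\rfloor\leq\frac{2j\mu}{p^\mu}\leq a. \]
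The automorphism $x^j$ identifies the kernel and cokernel of $\gamma-1$ with those of $\gamma-\zeta^j$, and $Q_j$ acts on the latter two modules as $c_j$.

For the invariants, filter $N$ by the submodules $\ker Q_j$. The operator $Q_j$ embeds $\ker Q_{j+1}/\ker Q_j$ into $N$, with image containing $c_jx^jN^\gamma$. For the coinvariants, filter $N$ by the submodules $Q_jN$. The natural map $Q_jN/Q_{j+1}N\to N/(\gamma-\zeta^j)N$ has image isomorphic to $c_jN_\gamma$. In both cases the $j$-th graded piece has length at least $\lambda_a(H)$ for $0\leq j\leq q$. There are more than $q$ such integers $j$, so $\lambda(N)\geq q\lambda_a(H)$.
\end{proof}

\begin{proposition}
\label{heis}
Let $\Gamma=\Z_p^d$, with basis $\gamma_1,\dots,\gamma_d$, act continuously and linearly on a discrete $\cO_C/p$-module $N$. Suppose that $N$ has automorphisms $x_1,\dots,x_d$ such that $\gamma_jx_j=\zeta x_j\gamma_j$ and $\gamma_lx_j=x_j\gamma_l$ for $l\neq j$. Then for all $i$,
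\[ \lambda_{2^d(b+2a)}\big(H^i(\Gamma,N)\big)\leq\Big(\frac{4\mu}{ap^\mu}\Big)^d\lambda_b(N). \]
\end{proposition}
\begin{proof}
Let $\Gamma_j$ be the closed subgroup generated by $\gamma_1,\dots,\gamma_j$. There are exact sequences
\[ 0\to H^{i-1}(\Gamma_{j-1},N)_{\gamma_j}\to H^i(\Gamma_j,N)\to H^i(\Gamma_{j-1},N)^{\gamma_j}\to0. \]
As $x_j$ commutes with $\Gamma_{j-1}$, Lemma~\ref{heis1} applies to the action of $x_j$ and $\gamma_j$ on $H^*(\Gamma_{j-1},N)$. Put $b_0=b$ and $b_j=2(b_{j-1}+a)$. Together with Lemma~\ref{subadd}, we get
\[ \max_i\lambda_{b_j}\big(H^i(\Gamma_j,N)\big)\leq\frac{4\mu}{ap^\mu}\,\max_i\lambda_{b_{j-1}}\big(H^i(\Gamma_{j-1},N)\big). \]
Since $b_d=2^d(b+2a)-2a$, the claim follows.
\end{proof}

\section{Finite covers of toric affinoids}
\label{sec:covers}

In this section, we study how a finite Galois cover behaves in the toric tower, keeping track of the dependence on its Galois group.

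\begin{notation}
\label{toric}
Let $d\geq1$. Fix a \emph{toric affinoid}, by which we mean an affinoid $V$ with a map to $\Spa C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$ that is a composite of rational embeddings and finite \'etale maps. Let $G$ be a finite group and $Y\to V$ a $G$-torsor, not necessarily connected.

Put $R_m=\cO_C\langle T_1^{\pm1/p^m},\dots,T_d^{\pm1/p^m}\rangle$. Let $V_m$ and $Y_m$ be the base changes of $V$ and $Y$ along $R_0[1/p]\to R_m[1/p]$, and put $A_m=\cO^+(V_m)$ and $B_m=\cO^+(Y_m)$. We write $R_\infty$, $A_\infty$ and $B_\infty$ for the uncompleted colimits over $m$. Thus $R_\infty$ is free over $R_m$ on the monomials $T^\alpha$ with $\alpha\in\Z[1/p]^d\cap[0,p^{-m})^d$.

The towers $V_\infty=\lim V_m$ and $Y_\infty=\lim Y_m$ are affinoid perfectoid \cite[\S 4]{Sch13}. They are torsors over $V$ and $Y$ under $\Gamma=\Z_p^d$. Here the basis element $\gamma_j$ multiplies $T_j^{1/p^m}$ by $\zeta_{p^m}$ and fixes the roots of the other coordinates, for a compatible system $(\zeta_{p^m})$ of primitive roots of unity.
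\end{notation}

\subsection{Taylor series at Shilov points}

The derivations $T_j\,\partial/\partial T_j$ extend uniquely to commuting continuous derivations $D_j$ of $\cO(V)$ and $\cO(Y)$. The formula
\[ \tau(f)=\sum_I\tau_I(f)z^I,\qquad\tau_I=\binom{D_1}{I_1}\cdots\binom{D_d}{I_d} \]
defines a $C$-algebra homomorphism $\tau:\cO(Y)\to\cO(Y)[[z]]$, with $\tau(T_j)=T_j(1+z_j)$ and $\tau(f)\equiv f \bmod z$.

\begin{proposition}
\label{radius}
There is an integer $e\geq1$, depending only on the toric affinoid $V$, such that for all $G$ and $Y$,
\[ \tau(\cO(Y))\subset\cO(Y)\langle z/\rho\rangle\qquad\text{with }\rho=|p|^{e+2s(G)}. \]
\end{proposition}
\begin{proof}
The $D_j$ are bounded operators on $\cO(V)$, and $|I!|\geq|p|^{|I|}$. Hence $\tau$ maps $\cO(V)$ into $\cO(V)\langle z/\rho_1\rangle$, where $\rho_1=|p|^{e-1}$ for some integer $e\geq1$. We show that this $e$ works. Put $\rho_0=|p|^e$ and $s=s(G)$.

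Recall that the Shilov boundary of $V$ is finite, and consists of the points that specialize to generic points of the reduction of $\cO(V)$; each such generic point has exactly one preimage (\cite[Proposition 2.4.4]{Ber}, see also \cite[Proposition 2.2]{BH}). Let $x$ be a Shilov point, with completed residue field $F$. The formula
\[ |g(x')|=\max_I|\tau_I(g)(x)|\,\rho_1^{|I|} \]
defines a rank one point $x'$ of $V$, and $|g(x')|\geq|g(x)|$ for all $g$. The prime ideal to which $x'$ specializes is therefore contained in the minimal prime to which $x$ specializes. So these primes agree, and $x'=x$. In other words, $|\tau_I(g)(x)|\rho_1^{|I|}\leq|g(x)|$ for all $g$ and $I$. It follows that the image of $\tau(g)$ in $F\langle z/\rho_0\rangle$ has norm $|g(x)|$, and is a unit if $g(x)\neq0$. Thus $\tau$ extends to an isometric homomorphism $F\to F\langle z/\rho_0\rangle$.

For a finite extension $E/F$, this extends uniquely to a homomorphism $\tau:E\to E[[z]]$ that is the identity modulo $z$. Say that $E$ is \emph{$\sigma$-convergent} if $\tau(E)\subset E\langle z/\sigma\rangle$. In that case, for $g\in E^\times$ the element $\tau(g)$ is a unit of a Tate algebra with constant term $g$. Therefore
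\begin{equation}
\label{unit}
\tau(g)=g(1+h),\qquad h(0)=0,\qquad\|h\|<1\text{ in }E\langle z/\sigma\rangle.
\end{equation}
Suppose that $E$ is $\sigma$-convergent and $E'/E$ is finite. Convergence of $E'$ at a radius $\leq\sigma$ can be tested on generators of $E'$ as an $E$-algebra. We consider three cases.
\begin{enumerate}
\item If $E'/E$ is unramified, then $E'$ is $\sigma$-convergent. Indeed, $E'=E[g]$, where $g$ is a root of a monic polynomial $P$ with integral coefficients and $|P'(g)|=1$. By \eqref{unit}, the coefficients of $\tau(P)-P$ have norm $<1$. Newton's method gives a root of $\tau(P)$ in $E'\langle z/\sigma\rangle$ with constant term $g$, and this root must be $\tau(g)$.
\item If $E'/E$ is abelian of degree $n$ prime to $p$, then $E'$ is $\sigma$-convergent. Indeed, $E'$ is generated by elements $g$ with $g^n\in E^\times$. For these, $\tau(g)=g(1+h)^{1/n}$ with $h$ as in \eqref{unit}, and the binomial series converges.
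\item If $E'/E$ is abelian of exponent $p$, then $E'$ is $|p|^2\sigma$-convergent. Indeed, the generators now satisfy $\tau(g)=g(1+h)^{1/p}$. As $h$ has no constant term, its norm at radius $|p|^2\sigma$ is less than $|p|^2\leq|p|^{p/(p-1)}$, so the binomial series again converges.
\end{enumerate}

Let $y\in Y$ lie over $x$. Its completed residue field $F'$ is Galois over $F$, with group contained in $G$. The inertia field is an extension of $F$ of type (1), and the fixed field of wild inertia is an extension of type (2) of the inertia field. Wild inertia is a $p$-subgroup of $G$, so $F'$ is reached by at most $s$ further extensions of type (3). Hence $F'$ is $\rho$-convergent for $\rho=|p|^{2s}\rho_0$. The maps $\tau$ on $\cO(Y)$ and on $F'$ are compatible, since $Y\to V$ is \'etale. So $|\tau_I(f)(y)|\rho^{|I|}\to0$ for every $f\in\cO(Y)$.

Finally, the supremum norm of an element of $\cO(Y)$ can be read off from its characteristic polynomial over $\cO(V)$. It is therefore attained at one of the finitely many points $y$ over the Shilov boundary of $V$. We conclude that $\|\tau_I(f)\|\rho^{|I|}\to0$.
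\end{proof}

\subsection{Effective decompletion}

We next convert the radius of convergence into a level of the tower.

\begin{proposition}
\label{decompletion}
Let $k\geq0$ be an integer and $\delta=p^{-k}$. If $m\geq e+k+2s(G)$, then the natural map
\[ B_m\otimes_{R_m}R_\infty\to B_\infty \]
is injective, and its cokernel is killed by $p^{d\delta}$.
\end{proposition}
\begin{proof}
Fix $n>m$, and put $q=p^{n-m}$ and $S_j=T_j^{1/p^n}$. Every $f\in\cO(Y_n)$ has a unique expression
\[ f=\sum_{\beta\in\{0,\dots,q-1\}^d}S^\beta f_\beta,\qquad f_\beta\in\cO(Y_m). \]
This gives injectivity, and it remains to show that $\|f_\beta\|\leq|p|^{-d\delta}\|f\|$.

Put $\sigma=|p|^{\delta/q}$, and consider the polydisc of radius $\sigma$ with coordinates $w_1,\dots,w_d$. Every $q$-th root of unity $\xi$ satisfies $v(\xi-1)\geq1/q$, so all roots of $(1+w_j)^q-1$ lie in the disc of radius $\sigma$. This polynomial is thus distinguished of degree $q$, with Gauss norm $\sigma^q=|p|^\delta$.

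If $u$ has valuation at least $t$, then $(1+u)^p-1$ has valuation at least $\min(pt,t+1)$. Apply this $m$ times, starting from $u=(1+w_j)^q-1$. After $k$ steps the valuation is at least $1$, and each further step adds at least $1$. So $(1+w_j)^{p^n}-1$ has Gauss norm at most $|p|^{m-k}\leq|p|^{e+2s(G)}$. By Proposition~\ref{radius}, we may substitute $z_j=(1+w_j)^{p^n}-1$ in $\tau(g)$ for every $g\in\cO(Y)$. Together with $S_j\mapsto S_j(1+w_j)$, this defines a homomorphism of affinoid algebras
\[ \tau':\cO(Y_n)\to\cO(Y_n)\langle w/\sigma\rangle. \]
In particular $\|\tau'(f)\|\leq\|f\|$.

Let $J$ be the (closed) ideal generated by the polynomials $(1+w_j)^q-1$. Modulo $J$, the map $\tau'$ fixes $\cO(Y)$ and the elements $S_j^q$, hence all of $\cO(Y_m)$. Therefore
\[ \tau'(f)\equiv\sum_\beta S^\beta f_\beta\,(1+w)^\beta\mod J. \]
The right side has degree $<q$ in each variable, so it is the remainder of $\tau'(f)$ under Weierstrass division, and its Gauss norm is at most $\|f\|$. Its coefficients in the basis $(w^\beta)$ thus have norm at most $\sigma^{-dq}\|f\|=|p|^{-d\delta}\|f\|$. The elements $S^\beta f_\beta$ are $\Z$-linear combinations of these coefficients, and $|S_j|=1$ everywhere on $Y_n$. This proves the estimate.
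\end{proof}

\subsection{Generators at infinite level}

The last input is a bound on the number of generators that does not depend on $G$.

\begin{proposition}
\label{generators}
Let $\Lambda$ be an $\F_p[G]$-module of dimension $r$, and put $M=(\Lambda\otimes_{\F_p}B_\infty/p)^G$. For every rational $\delta>0$, there are $u_1,\dots,u_{r+d}\in M$ such that $p^\delta M\subset\sum_jA_\infty u_j$.
\end{proposition}
\begin{proof}
Let $A^\flat$ and $B^\flat$ be the tilts of the $p$-adic completions of $A_\infty$ and $B_\infty$, and choose $t\in\cO_{C^\flat}$ with $t^\sharp=p$. Then $A^\flat/t=A_\infty/p$ and $B^\flat/t=B_\infty/p$. Put $M^\flat=(\Lambda\otimes_{\F_p}B^\flat)^G$. The Frobenius of $B^\flat$ induces a semilinear bijection $\varphi$ of $M^\flat$.

Rational subsets and finite \'etale covers are unchanged by tilting \cite[Theorems 6.3 and 7.9]{Sch12} and by completed perfection \cite[\S 3.1]{KL}. The tilt of the perfectoid torus is the completed perfection of the torus over $C^\flat$. Following the factorization of the toric chart, we see that $V_\infty^\flat$ is the completed perfection of an affinoid $U$ of dimension $d$ over $C^\flat$, and that $Y_\infty^\flat$ comes from a $G$-torsor $U'\to U$. Hence $M^\flat[1/t]$ is a base change of the projective $\cO(U)$-module $(\Lambda\otimes\cO(U'))^G$, which has rank $r$. By Forster's theorem \cite{Forster}, a projective module of rank $r$ over a noetherian ring of dimension $d$ is generated by $r+d$ elements.

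So $M^\flat[1/t]$ has generators $u'_1,\dots,u'_{r+d}$, which we may take in $M^\flat$. As $M^\flat$ is bounded, the open mapping theorem gives $t^NM^\flat\subset\sum_jA^\flat u'_j$ for some $N$. Applying $\varphi^{-l}$, we get
\[ t^{N/p^l}M^\flat\subset\sum_jA^\flat\varphi^{-l}(u'_j)\qquad\text{for all }l\geq0. \]

The cokernel of $M^\flat\to M$ embeds in $H^1(G,\Lambda\otimes B^\flat)$, which is killed by the image of the trace $B^\flat\to A^\flat$. This image contains a power of $t$ and is stable under $p$-th roots, so the cokernel is almost zero. We may thus take $u_j$ to be the image of $\varphi^{-l}(u'_j)$, for any $l$ with $N/p^l<\delta$.
\end{proof}

\section{Bounds for cohomology}

In this section, we combine the preceding results, first on affinoids and then on proper spaces. For an $\F_p$-local system $L$, we write $\sL=L\otimes_{\F_p}\cO^+/p$.

\subsection{The local estimate}

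Let $V$ be a toric affinoid and $V'\subset V$ an affinoid open. We write $V'\Subset V$ if the image of $\cO^+(V)\to\cO^+(V')/p$ is integral over $\cO_C/p$. The next theorem is a quantitative version of \cite[Lemma 5.6]{Sch13}.

\begin{theorem}
\label{local}
Suppose that $V'\Subset V$, and let $a>0$ be rational. There is a constant $c=c(V,V',a)$ with the following property. Let $G$ be a finite group, $Y\to V$ a $G$-torsor, $\Lambda$ an $\F_p[G]$-module of dimension $r\geq1$, and $L$ the associated local system. Then for all $i$,
\[ \lambda_a\Big(\im\big(H^i(V,\sL)\to H^i(V',\sL)\big)\Big)\leq c\,r\,(1+s(G))^d. \]
\end{theorem}
\begin{proof}
We use Notation~\ref{toric}. Choose $k\geq0$ such that $\delta=p^{-k}$ satisfies $2^d(3d+3)\delta\leq a$, and put
\[ m_0=e+k,\qquad m=m_0+2s(G),\qquad\mu=m+k. \]
Let $\fa$ be the kernel of $A_0\to\cO^+(V')/p$. The ring $A_{m_0}$ is integral over $A_0$, and is topologically of finite type over $\cO_C$ because $C$ is algebraically closed \cite[\S 6.3.5 and \S 6.4.3]{BGR}. So $A_{m_0}/\fa A_{m_0}$ is an integral $\cO_C/p$-algebra of finite type, and
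\[ c_0:=\lambda(A_{m_0}/\fa A_{m_0})<\infty. \]
Note that $\delta$, $m_0$ and $c_0$ do not depend on $G$, $Y$ or $\Lambda$.

\emph{Step 1: descent to level $\mu$.} Put $M=(\Lambda\otimes B_\infty/p)^G$. The natural maps $M\to H^0(V_\infty,\sL)$ and $H^i(\Gamma,M)\to H^i(V,\sL)$ are almost isomorphisms. This follows from the almost acyclicity of $\sL$ on affinoid perfectoids and the Cartan--Leray spectral sequence; see \cite[Lemmas 4.10 and 4.12, proof of Lemma 5.6]{Sch13}.

Put $M_m=(\Lambda\otimes B_m/p)^G$, and $M^{(n)}=M_m\otimes_{R_m}R_n$ for $m\leq n\leq\infty$. As $R_\infty$ is free over $R_m$, we have $M^{(\infty)}=(\Lambda\otimes(B_m\otimes_{R_m}R_\infty)/p)^G$. By Proposition~\ref{decompletion}, multiplication by $p^{d\delta}$ sends $B_\infty$ into $B_m\otimes_{R_m}R_\infty$. We obtain maps
\[ \iota:M^{(\infty)}\to M\qquad\text{and}\qquad\iota':M\to M^{(\infty)} \]
which are $\Gamma$-equivariant and $A_m\otimes_{R_m}R_\infty$-linear, with both composites equal to $p^{d\delta}$.

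The module $M^{(\infty)}$ is the direct sum of $M^{(\mu)}$ and of $\Gamma$-stable submodules $T^\alpha M_m$, where some $\alpha_j$ has denominator at least $p^{\mu+1}$. Since $\gamma_j^{p^m}$ acts trivially on $M_m$, it acts on such a summand by a $p$-power root of unity $\xi$ of order at least $p^{k+1}$. Elements of $\Gamma$ act trivially on $\Gamma$-cohomology, so $H^i(\Gamma,T^\alpha M_m)$ is killed by $\xi-1$, whose valuation is at most $\delta$. Altogether, the cokernel of
\begin{equation}
\label{descent}
H^i(\Gamma,M^{(\mu)})\to H^i(V,\sL)
\end{equation}
is killed by $p^{(d+2)\delta}$.

\emph{Step 2: restriction to $V'$.} Put $N=M^{(\mu)}/\fa M^{(\mu)}$, and let $V'_\infty$ be the preimage of $V'$ in $V_\infty$. The ideal $\fa$ is fixed by $\Gamma$ and kills $H^0(V'_\infty,\sL)$. So the composite of \eqref{descent} with restriction to $V'$ factors through $H^i(\Gamma,N)$. Writing $H$ for the image in the theorem, we find that $p^{(d+2)\delta}H$ is a subquotient of $H^i(\Gamma,N)$.

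\emph{Step 3: the size of $N$.} We claim that
\begin{equation}
\label{size}
\lambda_{(2d+1)\delta}(N)\leq c_0\,(r+d)\,p^{\mu d}.
\end{equation}
Choose $u_1,\dots,u_{r+d}\in M$ as in Proposition~\ref{generators}. Proposition~\ref{decompletion} for the trivial group shows that $p^{d\delta}A_\infty\subset A_{m_0}\otimes_{R_{m_0}}R_\infty$. Hence $p^{(d+1)\delta}M\subset\sum_j(A_{m_0}\otimes_{R_{m_0}}R_\infty)u_j$. Applying $\iota'$ and using $\iota'\iota=p^{d\delta}$, we get
\[ p^{(2d+1)\delta}M^{(\infty)}\subset\sum_j(A_{m_0}\otimes_{R_{m_0}}R_\infty)\,\iota'(u_j). \]
Choose $n\geq\mu$ such that all the $\iota'(u_j)$ lie in $M^{(n)}$. An $R_n$-linear retraction $R_\infty\to R_n$ induces a retraction $M^{(\infty)}\to M^{(n)}$, and applying it gives
\[ p^{(2d+1)\delta}M^{(n)}\subset\sum_j(A_{m_0}\otimes_{R_{m_0}}R_n)\,\iota'(u_j). \]
Now reduce modulo $\fa$. As an $\cO_C$-module, $M^{(n)}/\fa M^{(n)}$ is a sum of $p^{(n-\mu)d}$ copies of $N$, while $(A_{m_0}/\fa A_{m_0})\otimes_{R_{m_0}}R_n$ has length $c_0p^{(n-m_0)d}$. Therefore
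\[ p^{(n-\mu)d}\,\lambda_{(2d+1)\delta}(N)\leq(r+d)\,c_0\,p^{(n-m_0)d}. \]
The auxiliary level $n$ cancels, and \eqref{size} follows.

\emph{Step 4: conclusion.} Apply Proposition~\ref{heis} to $N$, with $x_j=T_j^{1/p^\mu}$ and with $(\delta,(2d+1)\delta)$ in place of $(a,b)$. By \eqref{size},
\[ \lambda_{2^d(2d+3)\delta}\big(H^i(\Gamma,N)\big)\leq c_0\,(r+d)\,(4\mu/\delta)^d. \]
Since $2^d(2d+3)+(d+2)\leq 2^d(3d+3)+1$, Step 2 shows that the right side bounds $\lambda_{a+\delta}(H)$, and hence $\lambda_{2a}(H)$. As $\mu=e+2k+2s(G)$ and $r+d\leq(d+1)r$, this is the asserted estimate with $2a$ in place of $a$. Since $a$ was arbitrary, the theorem follows.
\end{proof}

\subsection{Proper spaces}

We shall use two results of Scholze about a smooth proper rigid space $X/C$ of pure dimension $d$.
\begin{enumerate}
\item \emph{Primitive comparison} \cite[Theorem 5.1]{Sch13}: For an $\F_p$-local system $L$, the group $H^i(X,L)$ is finite, it vanishes for $i>2d$, and $H^i(X,L)\otimes\cO_C/p\to H^i(X,\sL)$ is an almost isomorphism.
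\item \emph{Nested covers} \cite[Lemma 5.3]{Sch13}: For every $N$, there are finite affinoid covers $\{V_j^{(l)}\}_j$ of $X$, for $0\leq l\leq N$, such that each $V_j^{(0)}$ is toric, each $V_j^{(0)}\cap V_{j'}^{(0)}$ is rational in $V_j^{(0)}$, and each $V_j^{(l+1)}$ is a rational subset of $V_j^{(l)}$ whose closure in $X$ lies in $V_j^{(l)}$.
\end{enumerate}
The following standard fact connects these covers with Theorem~\ref{local}.

\begin{lemma}
\label{inner}
Let $V'\subset V$ be affinoid opens of a proper rigid space $X/C$, with $V$ toric. If the closure of $V'$ lies in $V$, then $V'\Subset V$.
\end{lemma}
\begin{proof}
Let $S\subset\cO(V')$ be the integral closure of $\cO_C+\cO(V')^{\circ\circ}$. By properness, the inclusion of $V'$ extends to a map $\Spa(\cO(V'),S)\to X$ \cite[\S 5.1]{Huber}. As $V'$ is dense in the source, this map lands in $V$. So every $f\in\cO^+(V)$ restricts to an element of $S$. Then $P(f)$ is topologically nilpotent on $V'$ for some monic $P\in\cO_C[T]$, and a power of $P(f)$ lies in $p\cO^+(V')$.
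\end{proof}

By Example~\ref{GLr}, the next result implies Theorem~\ref{main}. The statement there about a cover $f:Y\to X$ is the case $L=f_*\F_p$.

\begin{theorem}
\label{global}
Let $X$ be a proper rigid space over $C$ of dimension $d$. There is a constant $c=c(X)$ such that for every finite field $\kappa$ of characteristic $p$ and every $\kappa$-local system $L$ of rank $r$ on $X$,
\[ \sum_i\dim_\kappa H^i(X,L)\leq c\,r\,(1+s(L))^d. \]
\end{theorem}
\begin{proof}
Restriction of scalars to $\F_p$ multiplies the rank and all dimensions by $[\kappa:\F_p]$, and does not change $s(L)$. So we may assume $\kappa=\F_p$. The case $d=0$ is trivial, and we assume $d\geq1$.

Suppose first that $X$ is smooth. We may assume that $X$ is connected. Then $L$ is associated with a torsor under its monodromy group $G$, and $s(G)=s(L)$. Choose nested covers with $N=2d+1$. For a nonempty set $J$ of indices, put $V_J^{(l)}=\bigcap_{j\in J}V_j^{(l)}$. This is a rational subset of a toric affinoid, hence toric, and $V_J^{(l+1)}\Subset V_J^{(l)}$ by Lemma~\ref{inner}.

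Fix $i\leq2d$, and put $W=H^i(X,\sL)$ and $a=1/(4d+2)$. The $l$-th cover gives a \v{C}ech spectral sequence
\[ E_1^{t,u}(l)=\bigoplus_{|J|=t+1}H^u(V_J^{(l)},\sL)\ \Longrightarrow\ H^{t+u}(X,\sL), \]
and hence a filtration $W=\Fil^0(l)\supset\dots\supset\Fil^{i+1}(l)=0$. Restriction maps the $l$-th spectral sequence to the $(l+1)$-th, inducing the identity on $W$. In particular $\Fil^t(l)\subset\Fil^t(l+1)$. Define
\[ W_l=\Fil^0(0)\cap\Fil^1(1)\cap\dots\cap\Fil^l(l)\qquad(0\leq l\leq i+1), \]
so that $W_0=W$ and $W_{i+1}=0$. The quotient $W_l/W_{l+1}$ embeds into
\[ \frac{\Fil^l(l)}{\Fil^l(l)\cap\Fil^{l+1}(l+1)}=\im\big(E_\infty^{l,i-l}(l)\to E_\infty^{l,i-l}(l+1)\big), \]
which is a subquotient of the image of $E_1^{l,i-l}(l)\to E_1^{l,i-l}(l+1)$. Theorem~\ref{local}, applied to the finitely many pairs $V_J^{(l+1)}\Subset V_J^{(l)}$, therefore gives
\[ \lambda_a(W_l/W_{l+1})\leq c'\,r\,(1+s(L))^d, \]
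with $c'$ independent of $L$. Since $(i+1)a\leq1/2$, Lemma~\ref{subadd} yields $\lambda_{1/2}(W)\leq(i+1)\,c'\,r\,(1+s(L))^d$. By primitive comparison, $\lambda_{1/2}(W)=\frac12\dim H^i(X,L)$. Summing over $i\leq2d$ settles the smooth case.

In general, we argue by induction on $d$. We may assume that $X$ is reduced. Let $Z$ be its singular locus. By resolution of singularities \cite[\S 5.2]{Temkin}, there is a proper map $f:X'\to X$ with $X'$ smooth of dimension $d$, which is an isomorphism over $X\smallsetminus Z$, and for which $E=f^{-1}(Z)$ is nowhere dense in $X'$. The cone of $L\to Rf_*f^*L$ is supported on $Z$. Proper direct images of Zariski-constructible sheaves, and in particular of local systems, commute with base change \cite[Theorem 3.15]{BH}. So we get an exact triangle
\[ R\Gamma(X,L)\to R\Gamma(X',L)\oplus R\Gamma(Z,L)\to R\Gamma(E,L). \]
The spaces $Z$ and $E$ are proper of dimension $<d$, and pullback does not increase $s(L)$. The bound for $X$ follows from the bounds for $X'$, $Z$ and $E$.
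\end{proof}

\section{Fundamental groups}

In this section, $X$ is a connected proper rigid space over $C$, and $\pi$ is its \'etale fundamental group.

\subsection{Extensions by pro-$p$ groups}

A finite $\pi$-module $\Lambda$ defines a local system on $X$. The Cartan--Leray spectral sequence for the tower of all finite \'etale covers gives $H^1(\pi,\Lambda)=H^1(X,\Lambda)$ and $H^2(\pi,\Lambda)\subset H^2(X,\Lambda)$. So Theorem~\ref{global} bounds both groups when $\Lambda$ is killed by $p$.

We also need Lubotzky's criterion \cite[Theorem 0.3]{Lubotzky}: a finitely generated profinite group $\Pi$ is finitely presented if and only if there is a constant $c$ such that $\dim H^2(\Pi,\Lambda)\leq c\dim\Lambda$ for all primes $\ell$ and all finite dimensional continuous $\F_\ell$-representations $\Lambda$.

\begin{theorem}
\label{pi1}
Let $Q=\pi/K$ be a quotient with $s(Q)<\infty$. Let $K'$ be the kernel of the map from $K$ to its maximal pro-$p$ quotient, and put $\Pi=\pi/K'$.
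\begin{enumerate}
\item If $Q$ is finitely generated, then so is $\Pi$.
\item If $Q$ is finitely presented, then so is $\Pi$.
\item If $Q$ is the maximal prime-to-$p$ quotient of $\pi$, then $\Pi$ is finitely generated.
\end{enumerate}
\end{theorem}
\begin{proof}
The normal pro-$p$ subgroup $P=K/K'$ acts trivially on every simple $\F_p$-representation $\Lambda$ of $\Pi$. The local system attached to such a $\Lambda$ thus has Frattini length at most $s(Q)$. By Theorem~\ref{global}, there is an integer $c$ such that
\begin{equation}
\label{linear}
\dim H^i(\pi,\Lambda)\leq c\dim\Lambda\qquad\text{for $i=1,2$ and all such $\Lambda$.}
\end{equation}

(1) We use a counting argument of Gasch\"utz \cite{Gaschutz}. Choose $n\geq c+2$ such that $Q$ is generated by $n$ elements. It suffices to show that every finite quotient $G$ of $\Pi$ is generated by $n$ elements. We argue by induction on the order of the image of $P$ in $G$, the claim being clear if this image is trivial.

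Otherwise, let $\Lambda$ be a minimal normal subgroup of $G$ inside the image of $P$. It is a simple $\F_p$-representation of $\Pi$. By induction, $G/\Lambda$ has a generating $n$-tuple, and this tuple has $|\Lambda|^n$ lifts to $G$. A lift that does not generate $G$ generates a complement of $\Lambda$, and each complement contains exactly one lift. Inflation is injective on $H^1$, so by \eqref{linear} the number of complements is at most
\[ |Z^1(G/\Lambda,\Lambda)|\leq|\Lambda|\cdot|H^1(\pi,\Lambda)|\leq|\Lambda|^{c+1}<|\Lambda|^n. \]
Hence some lift generates $G$.

(2) By (1), it suffices to check Lubotzky's criterion. For $\ell\neq p$, we have $H^2(\Pi,\Lambda)=H^2(Q,\Lambda^P)$, and the criterion for $Q$ applies. For $\ell=p$, we may assume by d\'evissage that $\Lambda$ is simple. The group $K'$ has no nontrivial pro-$p$ quotient, so $H^1(K',\Lambda)=0$. Thus $H^2(\Pi,\Lambda)$ injects into $H^2(\pi,\Lambda)$, and \eqref{linear} applies.

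(3) Here $s(Q)=0$. Galois covers of degree prime to $p$ are tame, so $Q$ is a quotient of the tame fundamental group of $X/C$. That group is finitely generated for every connected quasicompact and quasiseparated rigid space over $C$ \cite{AHLS}. Now apply (1).
\end{proof}

\subsection{Some questions}
\label{ss:questions}

The factor $(1+s(L))^d$ enters through Lemma~\ref{heis1}, where it reflects the valuations of the differences of $p^\mu$-th roots of unity. Our argument treats the toric charts one at a time, and we do not see how to avoid this loss without comparing the ramification of $L$ on different charts.

\begin{question}
Is $\sum_i\dim H^i(X,L)$ bounded by a constant multiple of the rank, for all $\F_p$-local systems $L$ on $X$? Is the same true for $\F_\ell$-local systems, with a constant independent of the prime $\ell$?
\end{question}

By the proof of Theorem~\ref{pi1}~(1), a positive answer to both parts in degree one would show that the maximal prosolvable quotient of $\pi$ is finitely generated.

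\end{document}
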